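# Spin-wave theory gives the spectral gap in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quantum spin systems in any dimension, with large spin or with interactions of long finite range (the Kac limit). Suppose the classical energy has a nondegenerate minimum, or finitely many such minima related by symmetry and separated by a local energy barrier. We prove that the quantum Hamiltonian is gapped, and that its gap equals the prediction of linear spin-wave theory up to an error that is uniform in the volume. For large spin the same holds for the whole low-lying multi-magnon spectrum. For inequivalent minima we prove that the spin-wave zero-point energy selects the ground state. No weak coupling, sign condition, reflection positivity or explicit ground state is required.

## 1. Introduction

Linear spin-wave theory expands the classical energy of a magnet to second order and quantizes the resulting oscillators. It is expected to become exact for large spin or long interaction range, with the infinite-volume limit taken first. The obstacle is that the error of the expansion is proportional to the volume, while the gap is of order one.

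**Previous results.** Manai and Warzel [1] proved the spin-wave formula for the low-energy spectrum of permutation-invariant mean-field systems, and asked whether this description helps in Kac-type limits. Related theorems hold for mean-field Bose gases [2,3] and for Toeplitz operators on a fixed phase space [4]. For the Bose gas, [5] lets the volume grow at a restricted rate. None of these estimates is uniform in the volume.

Volume-independent gaps are known for small perturbations of classical or suitable frustration-free Hamiltonians [6–10]. They are also known for models with special structure:

- the ferromagnetic XXZ chain, including its large-spin behaviour [11–13];
- Lee–Yang Hamiltonians in a field [14,15];
- the spin-one Heisenberg chain, in the recent preprint [16].

Dimension-independent semiclassical results exist for a class of scalar Schrödinger operators [17]. Spin-wave theory has been justified for the free energy of the Heisenberg ferromagnet [18,19]. Order by disorder at large spin $S$ was proved in [20] for reflection-positive models at inverse temperatures $\beta\ll\sqrt S$.

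**What is new.** To my knowledge, no general theorem derived even the existence of a volume-independent gap for quantum spins from a nondegenerate classical minimum. Theorems 1–3 do this, identify the gap, and treat discrete symmetry breaking and zero-temperature order by disorder. In particular, they answer the Kac-limit question of [1] for nondegenerate minima. Critical points and continuous families of minima are not covered.

**Method.** We conjugate the Hamiltonian by a slow real-time evolution. This makes each local term almost annihilate the classical ground states (Sections 3–5). The resulting frustration-free operator is analysed on mesoscopic regions, where the bosonic approximation is accurate. A random partition transfers the estimates to arbitrary volume (Section 6), in the spirit of finite-size criteria [21]. The remainder is removed by quasi-adiabatic continuation (Section 7), following the ideas of [9,10,22].

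## 2. Setting and results

Fix integers $k\ge2$ and $d\ge1$. The large parameter is $n$.

**Geometry.** There are finitely many *sites* $i$, each with a Hilbert space of dimension between $2$ and $k$. They are partitioned into *cells* $z$ with $n\le |z|\le kn$. Let $\Lambda$ be a finite indexed family of *blocks* $X$, each a union of at most $k$ cells, covering all cells. Two blocks are adjacent if they intersect. We assume that this graph is connected and that its balls satisfy
$$|B_r(X)|\le k(1+r)^d .$$
The volume $|\Lambda|$ is arbitrary.

**Hamiltonian.** A *mean-field operator* on $X$ is a sum $\sum_{Z\subset X,\,|Z|\le k}O_Z$, where $O_Z$ is self-adjoint, acts on the sites in $Z$, and has norm at most $kn^{1-|Z|}$. We consider
$$H=\sum_{X\in\Lambda}h_X,\qquad h_X=h_X^0+n^{-1}h_X^1,$$
with mean-field operators $h_X^0,h_X^1$ on $X$. The classical energy of a pure product state $\varphi=\bigotimes\varphi_i$ is $\mathcal E_X(\varphi)=\langle\varphi,h^0_X\varphi\rangle$.

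**Wells.** Let $\omega^1,\dots,\omega^q$, with $q\le k$, be pure product states. For a set of sites $Y$ put
$$N_Y^\alpha=\sum_{i\in Y}\big(1-|\omega_i^\alpha\rangle\langle\omega_i^\alpha|\big),$$
and write $N_Y^\alpha(\varphi)$ for its expectation. Our hypothesis is purely classical:
$$\mathcal E_X(\omega^\alpha)=0,\qquad \mathcal E_X(\varphi)\ge \tfrac1k\min_\alpha N_X^\alpha(\varphi),\qquad N_z^\alpha(\omega^\beta)\ge \tfrac nk\quad(\alpha\ne\beta).\tag{W}$$
For $q=1$ it suffices that the total energy has a nondegenerate minimum:
$$\sum_X\big(\mathcal E_X(\varphi)-\mathcal E_X(\omega^1)\big)\ge \tfrac1k\sum_zN^1_z(\varphi).\tag{W$'$}$$

A *symmetry* is a product of one-site unitaries that commutes with all $h^0_X,h^1_X$ and permutes the wells up to phases. Wells related by a symmetry are *equivalent*.

**Spin waves.** Fix a well $\omega$. Let $\mathfrak h=\bigoplus_i\omega_i^\perp$, with an orthonormal basis chosen in each summand. For $\varphi_i=\sqrt{1-|\xi_i|^2}\,\omega_i+\xi_i$, write the quadratic Taylor term of $\mathcal E_X$ as
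$$\langle\xi,\mathsf A_X\xi\rangle+\operatorname{Re}\langle\xi,\mathsf B_X\bar\xi\rangle,$$
with $\mathsf A_X$ Hermitian and $\mathsf B_X$ symmetric. Put
$$\mathsf H_X=\begin{pmatrix}\mathsf A_X&\mathsf B_X\\ \bar{\mathsf B}_X&\bar{\mathsf A}_X\end{pmatrix},\qquad \Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The *spin-wave frequencies* $\lambda_1\le\lambda_2\le\cdots$ are the positive eigenvalues of $\Sigma\sum_X\mathsf H_X$. The *spin-wave gap* is $\gamma=\lambda_1\ge1/k$. With $\kappa_X=n^{-1}\langle\omega,h_X^1\omega\rangle$, the *zero-point energy* of the well is
$$E_{\rm sw}=\sum_X\big(\kappa_X-\tfrac12\operatorname{Tr}\mathsf A_X\big)+\tfrac12\sum_l\lambda_l .$$

Let $\mu_0\le\mu_1\le\cdots$ list the free-magnon energies $\sum_l m_l\lambda_l$, $m_l\in\mathbb N_0$, with multiplicity and each repeated $q$ times. Let $E_0\le E_1\le\cdots$ be the eigenvalues of $H$.

**Theorem 1 (gap).** *Let $0<\varepsilon<1/10$. There is $n_0=n_0(k,d,\varepsilon)$, independent of the volume, such that the following holds for $n\ge n_0$. Assume (W) with all wells equivalent, or $q=1$ and (W′). Then:*

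*(a) $E_{q-1}-E_0\le n^{-1/2+\varepsilon}$ and $|E_q-E_0-\gamma|\le n^{-1/2+\varepsilon}$.*

*(b) For every $j$,*
$$\big|\min(E_j-E_0,2\gamma)-\min(\mu_j,2\gamma)\big|\le n^{-1/2+\varepsilon}.$$

*(c) $E_{q-1}-E_0\le C_{p,n}|\Lambda|^{-p}$ for every $p$. The span of the lowest $q$ eigenvectors has an orthonormal basis $(\Psi_\alpha)$ with $\langle\Psi_\alpha,N_z^\alpha\Psi_\alpha\rangle\le n^{1/2+\varepsilon}$ for every cell $z$.*

For $q>1$, part (c) expresses spontaneous symmetry breaking.

**Theorem 2 (large spin).** *Suppose that $h^0_X$, $h_X^1$ and the wells are invariant under permutations within cells, and admit only symmetries that act identically on all sites of a cell. Assume the hypotheses of Theorem 1 only for product states that are constant on each cell. Restrict $H$ to the permutation-symmetric subspace, and compute the frequencies on the space $\mathfrak h_{\rm sym}$ of cellwise constant $\xi$. Then (a)–(c) hold, and*
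$$|E_j-E_0-\mu_j|\le n^{-1/2+\varepsilon}(1+\mu_j)^5\qquad\text{whenever }\mu_j\le n^{1/10}.\tag{2.1}$$

A spin $S$ is the symmetric subspace of $n=2S$ qubits. Any self-adjoint $h_X=S\,P_X(\mathbf S/S)$, with $P_X$ a polynomial of bounded degree and coefficients, has the required form: define $h^0_X$ by averaging each monomial over distinct qubits. The classical energy is then $S\,P_X(\mathbf m)$, and the $\lambda_l$ are the usual Holstein–Primakoff frequencies.

Call the system *homogeneous* if a group of site permutations maps cells to cells, fixes each well, and permutes the triples $(X,h_X^0,h_X^1)$ transitively.

**Theorem 3 (order by disorder).** *Let the system be homogeneous and satisfy (W). Suppose that wells $1,\dots,q_0$ are equivalent and that*
$$E^\alpha_{\rm sw}-E^1_{\rm sw}\ge|\Lambda|/k\qquad(\alpha>q_0).$$
*If $n,|\Lambda|\ge n_0$, the conclusions of Theorem 1 hold with only the first $q_0$ wells counted. The same is true in the setting of Theorem 2, with (2.1) further restricted to $\mu_j\le|\Lambda|/n_0$.*

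### Two examples

**XXZ antiferromagnet.** On an even torus in any dimension $d\ge1$, let
$$H=S^{-1}\sum_{\langle xy\rangle}\big(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y\big),\qquad\Delta>1 .$$
Take the bonds as blocks. Up to a constant, the bond energy is $S\big(\frac12|\mathbf m+\mathbf m'|^2+(\Delta-1)(1+m_3m_3')\big)$. It vanishes, nondegenerately, exactly at the two Néel states, and a $\pi$-rotation exchanges them. So for every $\Delta>1$ and large $S$ there are two Néel-ordered low-lying states. The gap above them is
$$2d\sqrt{\Delta^2-1}+O(S^{-1/2+\varepsilon}),$$
uniformly in the size of the torus.

**Kac–Ising model.** On a torus, let $H=-\sum_{i\ne j}J_{ij}\sigma^x_i\sigma^x_j-\Gamma\sum_i\sigma_i^z$. Here $\sum_jJ_{ij}=1$ and $J_{ij}\propto J((i-j)/\varrho)$, where $J\ge0$ is even, continuous and compactly supported, with $J(0)>0$.

Take as cells boxes whose side is a small multiple of $\varrho$, and as blocks sufficiently large cubes of cells. Share each term $-J_{ij}\big(\sigma_i^x\sigma_j^x+\frac\Gamma2(\sigma_i^z+\sigma_j^z)\big)$ equally among the blocks containing it. Up to a constant, its classical energy in Bloch coordinates is
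$$\tfrac12J_{ij}\Big[(x_i-x_j)^2+\sum_{l=i,j}\big(y_l^2+(z_l-\Gamma/2)^2\big)\Big].$$
This has one nondegenerate minimum for $\Gamma>2$, and two equivalent ones for $0\le\Gamma<2$. Label each site by its nearest well. In a block, the number of disagreeing pairs in equal or adjacent cells is at least $cn$ times the number of minority sites. This gives (W).

As $\varrho\to\infty$, the gap therefore tends to $2\sqrt{\Gamma(\Gamma-2)}$ and to $2\sqrt{4-\Gamma^2}$ respectively, uniformly in the volume. These are the Curie–Weiss values of [1].

### Conventions

Until Section 8 we assume (W), and number the wells so that $1,\dots,q_0$ form an equivalence class. Constants $C,c>0$ depend only on $k,d,\varepsilon$ and on any indicated subscripts, and $n$ is large. We write $O\approx O'$ if $\|O-O'\|\le Ce^{-cn}$. An operator has *bandwidth* $w$ with respect to $L$ if it does not connect eigenspaces of $L$ whose eigenvalues differ by more than $w$.

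## 3. One block

### 3.1 Bosonic expansion

Fix a well and drop its index. Identify the spin Hilbert space with the subspace of the Fock space over $\mathfrak h$ having at most one particle per site. Let $\Pi$ be the projection onto this subspace. Then $N_Y$ becomes the particle number in $Y$. Put
$$\mathbf h_X=\kappa_X+d\Gamma(\mathsf A_X)+\tfrac12\sum_{x,y}\big((\mathsf B_X)_{xy}a_x^\dagger a_y^\dagger+\text{h.c.}\big).$$

**Lemma 1.**
$$\|(h_X\Pi-\Pi\mathbf h_X)\psi\|\le Cn^{-1/2}\|(N_X+1)^{3/2}\psi\|,\tag{3.1}$$
$$cN_X-C\le\mathbf h_X\le C(N_X+1).\tag{3.2}$$

*Proof.* Expand one-site operators in the compressions of $1,a^\dagger_x,a_x,a_x^\dagger a_y$. In a mean-field operator, consider the monomials with $u$ creation sites, $v$ annihilation sites and $w$ sites of the last type. Their degree is $m=u+v+2w$, and their coefficients are $O(n^{1-u-v-w})$.

These coefficients form a kernel $\mathfrak h^{\otimes(v+w)}\to\mathfrak h^{\otimes(u+w)}$ that is block diagonal in the $w$ site labels. Each block has Hilbert–Schmidt norm $O(n^{1-m/2})$. The degree-$m$ part therefore satisfies
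$$\|O_m(N_X+1)^{-m/2}\|\le Cn^{1-m/2}.$$
By (W), the parts of $h^0_X$ of degrees $0$ and $1$ vanish. Its part of degree $2$ is $\Pi(\mathbf h_X-\kappa_X)\Pi$. Since $N_X\le Cn$ on the range of $\Pi$, this proves (3.1) with $\Pi\mathbf h_X\Pi$ in place of $\Pi\mathbf h_X$.

The on-site part of $\mathbf h_X$ commutes with $\Pi$. Call the rest $\mathbf h'$. Then $[a_x,\mathbf h']$ is linear in creation and annihilation operators at other sites, with a coefficient vector of norm $O(n^{-1/2})$. If $\psi=\Pi\psi$ and $x,y$ are modes at the same site, then
$$a_xa_y\mathbf h'\psi=[a_x,\mathbf h']a_y\psi+[a_y,\mathbf h']a_x\psi .$$
Since $1-\Pi\le\sum a_y^\dagger a_x^\dagger a_xa_y$, summed over such pairs, we get $\|(1-\Pi)\mathbf h_X\psi\|\le Cn^{-1/2}\|N_X\psi\|$. Taking adjoints sector by sector completes (3.1).

The upper bound in (3.2) follows from $\|\mathsf A_X\|+\|\mathsf B_X\|_{\rm HS}\le C$. For the lower bound (compare [23]), note that (W) gives $\mathsf H_X\ge1/k$ on the modes of $X$. Put $\mathsf A=\mathsf A_X-1/(2k)$ and $\mathsf B=\mathsf B_X$. Taking a Schur complement gives $\bar{\mathsf B}\mathsf A^{-1}\mathsf B\le\bar{\mathsf A}$. Expanding $\sum_x c_x^\dagger c_x\ge0$ for the vector $(c_x)=\mathsf A^{1/2}a+\mathsf A^{-1/2}\mathsf Ba^\dagger$ yields
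$$d\Gamma(\mathsf A)+\tfrac12\sum(\mathsf B_{xy}a_x^\dagger a_y^\dagger+\text{h.c.})\ge-\tfrac12\operatorname{Tr}\bar{\mathsf B}\mathsf A^{-1}\mathsf B.\tag{3.3}$$
The trace is bounded by $C$. ∎

### 3.2 A commuting reference Hamiltonian

For $\alpha\ne\beta$, a two-dimensional computation gives
$$\|e^{-N_i^\alpha}e^{-N_i^\beta}\|\le1-c\big(1-|\langle\omega_i^\alpha,\omega_i^\beta\rangle|^2\big).$$
Hence $\|e^{-N_z^\alpha}e^{-N_z^\beta}\|\le e^{-cn}$. For a small constant $\theta>0$, the subspaces $\{N_z^\alpha<\theta n\}$ of a cell are therefore orthogonal up to $e^{-cn}$.

Take the polar decomposition of the summation map from their direct sum into the Hilbert space of the cell. It gives isometries $\iota_z^\alpha$ with orthogonal ranges, exponentially close to the inclusions. Define
$$\tilde N_z^\alpha=\iota_z^\alpha N_z^\alpha\iota_z^{\alpha\dagger}+\lceil\theta n\rceil(1-\iota_z^\alpha\iota_z^{\alpha\dagger}),\qquad \Omega_\alpha=\bigotimes_z\iota_z^\alpha\omega_z^\alpha .$$
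The $\tilde N_z^\alpha$ all commute. Their spectral projections are exponentially close to those of $\min(N_z^\alpha,\lceil\theta n\rceil)$. On a block they have only polynomially many joint spectral projections. Thus
$$h_X\approx\text{a self-adjoint operator on $X$ of bandwidth $k$ with respect to every }\tilde N_z^\alpha.\tag{3.4}$$

Write $\tilde N^\alpha_X$ and $\tilde N^\alpha_B$ for sums over the cells of a block $X$ or of a family $B\subset\Lambda$. Fix a smooth nondecreasing function $f$ with $f(t)\le t$, such that $f(t)=t$ for $t\le\theta/4$ and $f$ is constant for $t\ge\theta/2$. With $\bar f=f(\infty)-f$, set
$$\nu_X=nf\big(\min_\alpha\tilde N_X^\alpha/n\big)\approx nf(\infty)-n\sum_\alpha\bar f(N_X^\alpha/n).\tag{3.5}$$
The approximation holds because $\tilde N^\alpha_X<\theta n$ for at most one $\alpha$.

For connected $B$ and $0\le M<\theta n/4$, put
$$\mathcal N_B=\sum_{X\in B}\nu_X,\qquad P_{B,M}=\sum_\alpha\mathbf 1(\tilde N_B^\alpha\le M),\qquad Q_B=1-P_{B,0}.$$
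We omit the index $B$ when $B=\Lambda$. On a joint eigenvector with $\mathcal N_B\le M$, each block lies in one well, and overlapping blocks lie in the same well. Consequently
$$\mathcal N_B\ge M(1-P_{B,M}),\qquad \mathcal N_B\ge Q_B.\tag{3.6}$$

**Lemma 2.** $c\nu_X-C\le h_X\le C(\nu_X+1)$.

*Proof. Step 1.* We show that the lowest eigenvalue of a mean-field operator is at least its minimum over product states, minus $Cn^{3/4}$. The argument follows Brandão and Harrow [24].

Measure the sites of a ground state in uniformly random order, using fixed informationally complete one-site measurements. Let $s_t$ be the average entropy of outcome $t+1$ conditional on the first $t$ outcomes. This sequence is bounded and nonincreasing. Hence $s_t-s_{t+k}\le Cn^{-1/2}$ for some $t\le\sqrt n$.

Condition on the first $t$ outcomes. For $l\le k$ further random sites, the mean relative entropy of their joint outcome with respect to the product of its marginals is $\sum_{j<l}(s_t-s_{t+j})\le Cn^{-1/2}$. By Pinsker's inequality and informational completeness, their conditional quantum state is on average within $Cn^{-1/4}$, in trace norm, of the product of its marginals. The terms meeting the first $t$ sites have total norm $O(\sqrt n)$. Mixed product states are averages of pure ones, so the claim follows.

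*Step 2.* By (W),
$$k\mathcal E_X(\varphi)\ge nf(\infty)-n\sum_\alpha\bar f(N_X^\alpha(\varphi)/n).$$
For a fixed polynomial $p$, the operator $np(N_X^\alpha/n)$ is mean-field, with a larger $k$. Its product-state expectation is $np(N^\alpha_X(\varphi)/n)+O(1)$. Approximating $\bar f$ uniformly by polynomials and using Step 1 gives $h_X\ge\nu_X/k-o(n)$, uniformly over our class of models.

*Step 3.* Fix a small $\theta'<\theta/8$. Choose smooth $\chi_0,\chi_1$ with $\chi_0^2+\chi_1^2=1$, where $\chi_0=1$ on $[0,\theta']$ and $\chi_0=0$ beyond $2\theta'$. Evaluate them at $\nu_X/n$. By (3.4) and $\|h_X\|\le Cn$, we have $\|[\chi_j,h_X]\|\le C$. Hence $h_X=\sum_j\chi_jh_X\chi_j+O(1)$.

On the range of $\chi_1$, Step 2 gives $\nu_X/(2k)\le h_X\le C\nu_X$ as forms. On the range of $\chi_0$, different wells decouple up to $e^{-cn}$, by (3.4). In each well, Lemma 1 gives
$$(c-C\sqrt{\theta'})\nu_X-C\le h_X\le C(\nu_X+1).$$
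This proves the lemma for small $\theta'$. ∎

## 4. Adiabatic dressing

Let $T=n^\sigma$. The symbol $\eta$ denotes a bound $n^{-1/2}T^m$, where $m$ depends only on $d$ and may increase from line to line. It increases finitely many times. We fix $\sigma=\sigma(d,\varepsilon)>0$ so small that $\eta\le n^{-1/2+\varepsilon/2}$ throughout.

Fix a smooth $s:[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. For connected $B\subset\Lambda$, let
$$H_B(\tau)=\sum_{X\in B}\big((1-s(\tau))\nu_X+s(\tau)h_X\big),\qquad iU_B'=TH_BU_B,\quad U_B(0)=1.$$
Define the dressed terms
$$g_X^B=\nu_X+\int_0^1s'\,U_B^\dagger(h_X-\nu_X)U_B\,d\tau .$$
Since $(U_B^\dagger H_BU_B)'=U_B^\dagger H_B'U_B$,
$$\sum_{X\in B}g_X^B=U_B(1)^\dagger H_B(1)U_B(1).\tag{4.1}$$

### 4.1 The bosonic counterpart

Fix a well. Replacing $\nu_X,h_X$ by $N_X,\mathbf h_X$ defines $\mathbf H_B,\mathbf U_B,\mathbf g_X^B$ on Fock space. The matrix of $\mathbf H_B$ is
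$$\mathsf H_B=\sum_{X\in B}\big((1-s)1_X+s\mathsf H_X\big),$$
and $c\le\mathsf H_B\le C$ on the modes of $B$.

The evolution acts on $(a,a^\dagger)$ by the matrix $\mathsf S$ solving $i\mathsf S'=T\Sigma\mathsf H_B\mathsf S$, $\mathsf S(0)=1$. We have $\mathsf S^\dagger\Sigma\mathsf S=\Sigma$ and $(\mathsf S^\dagger\mathsf H_B\mathsf S)'=\mathsf S^\dagger\mathsf H_B'\mathsf S$. Gronwall's inequality therefore gives $\|\mathsf S^{\pm1}\|\le C$.

Let $\mathsf t_X^B$ and $\mathsf p_X^B$ be the upper left and upper right blocks of
$$1_X+\int_0^1s'\,\mathsf S^\dagger(\mathsf H_X-1_X)\mathsf S\,d\tau .$$
Then
$$\mathbf g_X^B=e_X^B+d\Gamma(\mathsf t_X^B)+\tfrac12\sum\big((\mathsf p_X^B)_{xy}a_x^\dagger a_y^\dagger+\text{h.c.}\big),\qquad e_X^B=\kappa_X+\tfrac12\operatorname{Tr}(\mathsf t_X^B-\mathsf A_X).\tag{4.2}$$
Put $\mathsf t^B=\sum_{X\in B}\mathsf t_X^B$.

**Lemma 3.** *For every $p$, uniformly in $B$,*
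$$\|\mathsf p_X^B\|+\Big\|\sum_{X\in B}\mathsf p_X^B\Big\|\le C_pT^{-p}.$$
*Moreover $c\le\mathsf t^B\le C$, and the ordered eigenvalues of $\mathsf t^\Lambda$ are within $C_pT^{-p}$ of the $\lambda_l$.*

*Proof.* We use the standard adiabatic iteration (see [25]). Call a matrix function *regular* if each of its $\tau$-derivatives, including the zeroth, is bounded uniformly in $B,n,T$. Both matrices to be estimated are upper right blocks of $\int\mathsf S^{-1}\mathsf Y\mathsf S\,d\tau$, with $\mathsf Y$ regular and zero near the endpoints.

The matrix $\Sigma\mathsf H_B$ is similar, through $\mathsf H_B^{1/2}$, to a Hermitian matrix with no spectrum in $(-c,c)$. Its positive spectral projection $\pi$ is thus regular, and $\pi(0)=\operatorname{diag}(1,0)$. Solve $\mathsf W_0'=[\pi',\pi]\mathsf W_0$ with $\mathsf W_0(0)=1$. Then $\mathsf S_0=\mathsf W_0^{-1}\mathsf S$ satisfies the case $j=0$ of
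$$i\mathsf S_j'=T(\mathsf L_j+T^{-j-1}\mathsf R_j)\mathsf S_j,\qquad \mathsf L_j=\operatorname{diag}(\mathsf L_+,\mathsf L_-),$$
with regular coefficients and $\mathsf R_j=0$ near $\tau=0$.

For $j=0$, the map $\mathsf Z\mapsto\mathsf L_+\mathsf Z-\mathsf Z\mathsf L_-$ has the bounded inverse $\int_0^\infty e^{-t\mathsf L_+}(\cdot)\,e^{t\mathsf L_-}dt$. It remains boundedly invertible under $O(1/T)$ changes, and the other off-diagonal block is treated likewise. So we can choose a regular off-diagonal $\mathsf Z$ for which $\mathsf R_j+[\mathsf L_j,\mathsf Z]$ is block diagonal. The substitution $\mathsf S_j=(1+T^{-j-1}\mathsf Z)\mathsf S_{j+1}$ advances $j$ by one.

After $p$ steps, Duhamel's formula gives $\mathsf S=\mathsf W\mathsf D+O(T^{-p})$. Here $\mathsf W^{\pm1}$ are regular, $\mathsf D=\operatorname{diag}(\mathsf D_+,\mathsf D_-)$ solves $i\mathsf D'=T\mathsf L_p\mathsf D$, and $\mathsf D^{\pm1}$ are bounded. Write the upper right block of $\mathsf W^{-1}\mathsf Y\mathsf W$ as $\mathsf L_+\mathsf Z-\mathsf Z\mathsf L_-$. Integration by parts gives
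$$\int\mathsf D_+^{-1}(\mathsf L_+\mathsf Z-\mathsf Z\mathsf L_-)\mathsf D_-\,d\tau=\frac iT\int\mathsf D_+^{-1}\mathsf Z'\mathsf D_-\,d\tau .$$
Repeating this $p$ times proves the first claim.

Finally, $\mathsf t^B$ is the upper left block of $\mathsf G=(\mathsf S^\dagger\mathsf H_B\mathsf S)(1)$, and $c\le\mathsf G\le C$. For $B=\Lambda$, the $\lambda_l$ are the positive eigenvalues of $\mathsf G^{1/2}\Sigma\mathsf G^{1/2}$. Deleting the off-diagonal blocks of $\mathsf G$ changes this Hermitian matrix by $O(T^{-p})$. ∎

### 4.2 Mesoscopic regions

We restore the well index. On the cells of $B$, let
$$J_\alpha=\Big(\bigotimes_z\iota_z^\alpha\Big)\,\Pi\,\mathbf 1(N\le\theta n/4).$$
This is a partial isometry from Fock space onto $\{\tilde N^\alpha_B\le\theta n/4\}$. For one-particle operators $\mathsf t=(\mathsf t^\alpha)$, write
$$\mathcal T(\mathsf t)=\sum_\alpha J_\alpha\, d\Gamma(\mathsf t^\alpha)J_\alpha^\dagger .$$
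This operator commutes with $P_{B,M}$ and annihilates the range of $P_{B,0}$.

The constants $e_X^{B,\alpha}$ agree for equivalent wells. With $\chi_X^\alpha=\mathbf 1(\tilde N_X^\alpha\le\theta n/4)$, set
$$\Xi_X^B=\sum_{\alpha>q_0}(e_X^{B,\alpha}-e_X^{B,1})\chi_X^\alpha,\qquad \bar g_X^B=g_X^B-e_X^{B,1}-\Xi_X^B .$$

**Lemma 4.** *Let $B$ be connected, with $b=|B|\le n$, and let $0\le M<\theta n/4$. Then*
$$\sum_{X\in B}\bar g_X^B\ge c\mathcal N_B-Cb^2,\qquad \pm\bar g_X^B\le C(\mathcal N_B+b),\tag{4.3}$$
$$\big\|\big(\bar g_X^B-\mathcal T(\mathsf t_X^B)\big)P_{B,M}\big\|\le CTb\,n^{-1/2}(M+b)^4.\tag{4.4}$$

*Proof.* We first record an elementary fact. Suppose $L\ge1$, the operator $O$ has bounded bandwidth with respect to $L$, and $\pm O\le CL$. Then $\|L^pOL^{-p-1}\|\le C_p$. If also $O\ge cL$, then $\|L\psi\|\le C\|O\psi\|$.

To see this, round $L$ to be constant on spectral windows of a fixed length exceeding the bandwidth. Then $O$ is block tridiagonal, with blocks bounded by a constant times the value of $L$. This gives the first statement. The second follows from
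$$\operatorname{Re}(LO)=L^{1/2}OL^{1/2}+\tfrac12[L^{1/2},[L^{1/2},O]]\ge cL^2-C .$$

Take $L=\mathcal N_B+b$ and $\hat H=H_B(\tau)+C_0b$, with $C_0$ large. By Lemma 2, (3.4) and the fact above, $\hat H$ and $L$ are comparable both as forms and in graph norm. Exponentially small errors are harmless here because $b\le n$. Likewise $\pm H_B'\le C\hat H$ and $\|H_B'\psi\|\le C\|\hat H\psi\|$.

Gronwall's inequality applied to $U_B^\dagger\hat HU_B$ now gives $U_B^\dagger\hat HU_B\ge cL$. It also shows that the propagator between any two times is bounded in the norm $\|L\cdot\|$. The constants do not depend on $T$ or $b$. In particular $\|g_X^BL^{-1}\|\le C$.

In Fock space, (3.2) and Gronwall's inequality give $\mathbf U^\dagger N\mathbf U\le C(N+b)$ for the propagator $\mathbf U$ between any two times. The left side is quadratic, so it has bandwidth $2$. By the fact above, $\mathbf U$ is bounded in every norm $\|(N+b)^p\cdot\|$. Also $|e_X^{B,\alpha}|\le Cb$. Together with (4.1), these bounds prove (4.3).

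Let $O$ be $h_X$ or $\nu_X$, and let $\mathbf O$ be its bosonic counterpart. By (3.1),
$$\|L(OJ_\alpha-J_\alpha\mathbf O)\psi\|\le Cn^{-1/2}\|(N+b)^3\psi\|.$$
Here the commutator with the cutoff in $J_\alpha$ is supported where $N\ge cn$, so it obeys the same bound as (3.1). Duhamel's formula gives
$$\|L(U_BJ_\alpha-J_\alpha\mathbf U_B)\psi\|\le CTb\,n^{-1/2}\|(N+b)^3\psi\|,\tag{4.5}$$
and the same holds for the inverse evolutions. Dropping indices,
$$U^\dagger OUJ-J\mathbf U^\dagger\mathbf O\mathbf U=U^\dagger O(UJ-J\mathbf U)+U^\dagger(OJ-J\mathbf O)\mathbf U+(U^\dagger J-J\mathbf U^\dagger)\mathbf O\mathbf U .$$
Hence
$$\|(g_X^BJ_\alpha-J_\alpha\mathbf g_X^B)\psi\|\le CTb\,n^{-1/2}\|(N+b)^4\psi\|.$$
Lemma 3 with $p$ large gives $\|\mathsf p_X^B\|_{\rm HS}\le C_p\sqrt{nb}\,T^{-p}\le1/n$. So the pair term in (4.2) is absorbed in this error, and (4.4) follows. ∎

## 5. Locality

The terms of $H$ have norm of order $n$. We need a Lieb–Robinson bound [26] whose velocity is independent of $n$.

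For a tensor factor $i$, let $\delta_i(O)=\sup_u\|[u,O]\|$, where $u$ ranges over unitaries on that factor. By Haar averaging, $O$ is within $\sum_{i\in Z}\delta_i(O)$ of an operator acting trivially on $Z$. Hence
$$\|[O_Z,O]\|\le2\|O_Z\|\sum_{i\in Z}\delta_i(O).\tag{5.1}$$

**Lemma 5.** *Suppose a time-dependent Hamiltonian $G$ satisfies*
$$\|[G-u^\dagger Gu,O]\|\le\sum_jm_{ij}\delta_j(O)$$
*for all $O$ and all unitaries $u$ on the factor $i$. Suppose positive weights satisfy $\sum_iw_im_{ij}\le vw_j$. Then evolution for a time $t$, in either direction, increases $\sum_iw_i\delta_i(O)$ by a factor of at most $e^{v|t|}$.*

*Proof.* If $O'=i[G,O]$, then $D=uOu^\dagger-O$ satisfies
$$D'=i[G,D]+iu[G-u^\dagger Gu,O]u^\dagger .$$
Thus $\delta_i(O(t))\le\delta_i(O(0))+\int_0^t\sum_jm_{ij}\delta_j(O(t'))\,dt'$. Sum with the weights and apply Gronwall's inequality. ∎

By (5.1), for $G=\sum_ZG_Z$ we may take $m_{ij}=4\sum_{Z\ni i,j}\|G_Z\|$.

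For $H_B(\tau)$, with sites as factors, we may take $m_{ii}=C$, $m_{ij}=C/n$ for distinct sites sharing a block of $B$, and $m_{ij}=0$ otherwise. This is clear for the terms $h_X$. For $\nu_X$, use (3.5) and extend $\bar f$ to a function in $C_c^\infty(\mathbb R)$, written as $\bar f(x)=\int\hat f(t)e^{itx}dt$. With $N=N_X^\alpha$ we have $u^\dagger Nu=N+y$, where $y$ acts on site $i$ and $\|y\|\le1$. Then
$$n\bar f\Big(\frac{N+y}n\Big)-n\bar f\Big(\frac Nn\Big)=\int it\hat f(t)\int_0^1e^{irt(N+y)/n}\,y\,e^{i(1-r)tN/n}\,dr\,dt .$$
Each exponential is a product of one-site unitaries within $|t|/n$ of the identity. So the commutator of this expression with $O$ has norm at most $C\delta_i(O)+Cn^{-1}\sum_{j\in X}\delta_j(O)$, as required.

The distance of a site or cell from a set of blocks means the least distance of a block containing it. Use the weights $w_i=e^{\operatorname{dist}(i,B_r(X))}$. An operator $O$ supported on $B_r(X)$ and evolved for a time $t$ is then within
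$$Cn(1+r)^de^{C|t|-r'}\|O\|\tag{5.2}$$
of an operator supported on $B_{r+r'}(X)$. This holds in every connected $B$, with its own graph distance.

Set $R=\lceil C_1T\rceil$ with $C_1$ large. If $B'$ is the ball of radius $r\ge R$ about $X$ in the graph $B$, then
$$\|g_X^B-g_X^{B'}\|+\|\mathsf t_X^B-\mathsf t_X^{B'}\|_1\le n^{-2}e^{-r/2}.\tag{5.3}$$
For the first term, apply Duhamel's formula. Only the $O(r^d)$ blocks at distance $r+1$ contribute, and (5.2) bounds the result by $CTn^3r^de^{CT-r}$. For the second, the Dyson series of $1_X\mathsf S$ for $B$ and $B'$ agree through order $r$, and $\mathsf H_X-1_X$ has rank $O(n)$. This gives the bound $Cne^{CT-r}$. Since $T\gg\log n$, (5.3) follows. By (4.2), the same bound holds for $|e_X^B-e_X^{B'}|$.

## 6. A frustration-free normal form

For connected $B$ and $X\in B$, let $B'$ be the ball of radius $R$ about $X$ in the graph $B$. Define
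$$K_X^B=Q_{B'}\,\bar g_X^{B'}\,Q_{B'},\qquad K^B=\sum_{X\in B}K_X^B,\qquad K=K^\Lambda .$$
By (4.4) with $M=0$, (4.3) and (3.6),
$$\|K_X^B-\bar g_X^{B'}\|\le\eta,\qquad\pm K_X^B\le CR^d\mathcal N_{B'} .\tag{6.1}$$

Put $U=U_\Lambda(1)$ and $\Xi=\sum_X\Xi_X^{B_R(X)}$. By (4.1), (5.3) and (6.1), there is a scalar $E$ such that
$$U^\dagger HU=E+K+\Xi+V,\qquad V=\sum_Xv_X .\tag{6.2}$$
Here $\|v_X\|\le\eta$, and $v_X$ is within $\eta e^{-r/R}$ of an operator on $B_r(X)$ for every $r$. The operators $K$, $\Xi$ and $v_X$ commute with all symmetries.

We use the Calinescu–Karloff–Rabani random partition (see [27]).

**Lemma 6.** *Suppose a finite graph satisfies $|B_r(x)|\le C(1+r)^d$, and let $\ell\ge2$. There is a random partition into possibly empty sets $Y_x\subset B_{2\ell}(x)$ such that any given ball of radius $r\le\ell$ is cut with probability at most $Cr\ell^{-1}\log\ell$.*

*Proof.* Choose $\rho$ uniformly in $\{\ell+1,\dots,2\ell\}$ and order the vertices at random. Assign each vertex to the earliest vertex within distance $\rho$. The ball $B_r(x)$ is uncut if the earliest vertex of $B_{\rho+r}(x)$ lies in $B_{\rho-r}(x)$. Given $\rho$, this fails with probability at most $\log(|B_{\rho+r}(x)|/|B_{\rho-r}(x)|)$. The average over $\rho$ telescopes. ∎

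**Proposition 7.** *In every volume, $K\ge c\mathcal N$. Moreover, for $1\le M<\theta n/4$,*
$$\pm\big(K-\mathcal T(\mathsf t^\Lambda)P_M-P_M^\perp KP_M^\perp\big)\le\eta M^4\mathcal N .\tag{6.3}$$

*Proof.* Let $\ell=R^{2d+2}$. First consider a connected $B$ with $b=|B|\le C\ell^d$. By (5.3) and (6.1), $K^B$ is within $\eta$ of $\sum_{X\in B}\bar g_X^B$.

Take $M_0=C_2b^2$ with $C_2$ large. By (4.4), $K^BP_{B,M_0}$ is within $\eta$ of $\mathcal T(\mathsf t^B)P_{B,M_0}$. The latter operator commutes with $P_{B,M_0}$, and by Lemma 3 it is at least $c\mathcal N_BP_{B,M_0}$. On the complementary subspace, (4.3) and (3.6) give the lower bound $c\mathcal N_B$. Hence $K^B\ge c\mathcal N_B-\eta$.

Now $K^B=Q_BK^BQ_B$ exactly, so the additive error can be replaced by $\eta Q_B\le\eta\mathcal N_B$. Therefore $K^B\ge c\mathcal N_B$.

Apply Lemma 6 to $\Lambda$ and split the pieces into connected components. If $B_R(X)$ is uncut and $B$ is the component containing $X$, then $K_X^B=K_X^\Lambda$. Summing over components and using (6.1),
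$$K\ge c\mathcal N-CR^d\sum_{X:\,B_R(X)\text{ cut}}\mathcal N_{B_R(X)} .$$
Taking expectations gives
$$K\ge\big(c-CR^{2d+1}\ell^{-1}\log\ell\big)\mathcal N\ge\tfrac c2\mathcal N .$$

For (6.3), let $B=B_R(X)$ and $A_X=(K_X^\Lambda-\mathcal T(\mathsf t_X^B))P_{B,M}$. Then $A_X=Q_BA_XQ_B$, and $\|A_X\|\le\eta M^4$ by (4.4) and (6.1). By Cauchy–Schwarz and (3.6),
$$\Big|\Big\langle\psi,\sum_XA_X\psi'\Big\rangle\Big|\le\eta M^4\|\mathcal N^{1/2}\psi\|\,\|\mathcal N^{1/2}\psi'\| .$$
Since $P_M\le P_{B,M}$,
$$KP_M=\mathcal T\Big(\sum_X\mathsf t_X^{B_R(X)}\Big)P_M+\sum_XA_XP_M .$$
Telescoping (5.3) over successive balls gives
$$\Big\|\mathsf t^\Lambda-\sum_X\mathsf t_X^{B_R(X)}\Big\|\le C\sum_{r\ge R}r^dn^{-2}e^{-r/2}\le 1/n .$$
Insert these estimates into $K=P_M^\perp KP_M^\perp+KP_M+P_MK-P_MKP_M$, and use that $P_M$ commutes with $\mathcal N$. ∎

## 7. Removing the remainder

For connected $B$, let $P_B'$ project onto the span of the restrictions of $\Omega_1,\dots,\Omega_{q_0}$ to the cells of $B$. Put $Q_B'=1-P_B'$ and
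$$\mathcal N_B'=\mathcal N_B+\sum_{X\in B}\sum_{\alpha>q_0}\chi_X^\alpha\ \ge\ Q_B'.$$
We assume
$$\Xi\ge c\sum_X\sum_{\alpha>q_0}\chi_X^\alpha ,\tag{7.1}$$
which is vacuous when $q_0=q$. Then $(K+\Xi)P'=0$ and $K+\Xi\ge c_1\mathcal N'$ for a constant $c_1>0$.

**Proposition 8.** *There are a unitary $\mathcal Z$ and a scalar $E'$ such that*
$$\mathcal Z^\dagger U^\dagger HU\mathcal Z=E'+K+\Xi+W+W_0,$$
*where*
$$W=Q'WQ',\quad \pm W\le\eta\mathcal N',\qquad W_0=P'W_0P',\quad\|W_0\|\le\min(\eta,C_{p,n}|\Lambda|^{-p}).$$
*Also $\|\mathcal Z^\dagger O\mathcal Z-O\|\le\eta\|O\|$ whenever $O$ is supported on a ball of radius $R$.*

*Proof. The flow.* Let $G_\tau=K+\Xi+\tau V$. Choose a real even Schwartz function $F$ with integral $1$ and Fourier support in $(-c_1/2,c_1/2)$. Put $F_1(t)=\operatorname{sgn}(t)\int_{|t|}^\infty F$, and define
$$\Phi_X=\int F(t)\,e^{itG_\tau}v_Xe^{-itG_\tau}dt,\qquad D_X=\int F_1(t)\,e^{itG_\tau}v_Xe^{-itG_\tau}dt .$$
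Since $F_1'=\delta_0-F$, we have $i[G_\tau,D_X]=\Phi_X-v_X$. Solve $\partial_\tau\mathcal Z=i\sum_XD_X\mathcal Z$ with $\mathcal Z(0)=1$. Then
$$\partial_\tau(\mathcal Z^\dagger G_\tau\mathcal Z)=\sum_X\mathcal Z^\dagger\Phi_X\mathcal Z .\tag{7.2}$$

*Locality.* Let $\tilde H=U^\dagger HU-E$, so that $G_\tau=\tilde H-(1-\tau)V$. Fix $t$ and put $\rho=C(R+|t|)$ with $C$ large.

Conjugation by $e^{it'\tilde H}$ consists of evolutions of total duration $2T+|t'|$ to which (5.2) applies. For $|t'|\le|t|$, it follows that $e^{it'\tilde H}v_Xe^{-it'\tilde H}$ is a sum over $r$ of operators on $B_r(X)$ of norm at most $\eta e^{-r/\rho}$.

These operators generate the interaction-picture evolution of $G_\tau$ relative to $\tilde H$. Apply Lemma 5 to that evolution, with *cells* as factors and weights $e^{\operatorname{dist}(z,X)/(8\rho)}$. We may take $v=C\rho^{2d+1}$. So $e^{itG_\tau}v_Xe^{-itG_\tau}$ is within
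$$\eta\min\big\{1,\ \exp\big(C\rho^{2d+2}-r/(8\rho)\big)\big\}\le C_p\eta\,(1+r/\rho^{2d+3})^{-p}$$
of an operator on $B_r(X)$.

Put $R_1=R^{2d+3}$. Integrating against $F$ and $F_1$ shows that $\Phi_X$ and $D_X$ have norm at most $\eta$ and are within
$$\zeta(r)=C_p\,\eta\,(1+r/R_1)^{-p}\tag{7.3}$$
of operators on $B_r(X)$, for every $p$. The power of $T$ in $\eta$ does not depend on $p$.

Apply Lemma 5 once more, to $\mathcal Z$, with weights $(1+\operatorname{dist}(z,X)/R_1)^p$. Now $v\le C_p\eta R_1^{2d+1}\le C_p$. Hence (7.3) also holds for $\mathcal Z^\dagger\Phi_X\mathcal Z$, with a larger $\eta$. Summing the bounds on $\|[D_X,O]\|$ gives the last assertion of the proposition.

*Continuity argument.* Suppose that, throughout $[0,\tau_*]$, the lowest $q_0$ eigenvalues of $G_\tau$ are separated from the others by at least $c_1/2$. By the choice of $F$, each $\Phi_X$ commutes with their spectral projection. By (7.2), the corresponding projection of $\mathcal Z^\dagger G_\tau\mathcal Z$ commutes with the derivative of that operator. It is therefore constant, and equal to $P'$.

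Consequently
$$y_X=\int_0^{\tau_*}\mathcal Z^\dagger\Phi_X\mathcal Z\,d\tau-\text{const}$$
commutes with $P'$. By symmetry, we can choose the constant so that $\langle\Omega_\alpha,y_X\Omega_\alpha\rangle=0$ for all $\alpha\le q_0$.

Let $B=B_r(X)$, and let $y$ be a self-adjoint operator on $B$ within $\zeta(r)$ of $y_X$. Suppose some cell lies outside $B$. Different $\Omega_\alpha$ are orthogonal on that cell, so $\langle\Omega_\alpha,y\Omega_\beta\rangle=0$ for $\alpha\ne\beta$. Thus
$$\|y_XP'\|=\|P'y_XP'\|\le C\zeta(r).\tag{7.4}$$
The $\Omega_\alpha$ are products over cells, so also $\|yP_B'\|\le C\zeta(r)$. Hence $y_{X,r}=Q_B'yQ_B'$ is within $C\zeta(r)$ of $Q'y_XQ'$. If $B$ covers all cells, put $y_{X,r}=Q'y_XQ'$.

Each difference $y_{X,r}-y_{X,r-1}$ is unchanged by multiplication with $Q'_{B_r(X)}$ on either side. Telescoping gives
$$\pm Q'y_XQ'\le C\sum_{r\ge0}\zeta(r)\,\mathcal N'_{B_r(X)} .$$
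Summing over $X$, with $p=d+2$, shows that $W=\sum_XQ'y_XQ'$ satisfies $\pm W\le\eta\mathcal N'$.

A ball covering all cells has radius at least $c|\Lambda|^{1/d}-2$. By (7.4) and $\|y_X\|\le\eta$, the operator $W_0=\sum_XP'y_XP'$ therefore satisfies
$$\|W_0\|\le C_p\,\eta\,|\Lambda|\,(1+|\Lambda|^{1/d}/R_1)^{-p}.$$
Taking $p=d$, and then $p$ arbitrary, gives the two stated bounds.

The separation at $\tau_*$ is thus at least $c_1-2\eta>c_1/2$. By continuity of the eigenvalues, we can take $\tau_*=1$. ∎

## 8. Proofs of the theorems

Assume (7.1). For $1\le M\le Cn^{1/10}$, set
$$K_M=\mathcal T(\mathsf t^\Lambda)P_M+P_M^\perp KP_M^\perp+\Xi .$$
By Lemma 3 and Proposition 7, $K_M\ge c\mathcal N'$. Propositions 7 and 8 give
$$(1-\eta M^4)K_M-\eta\ \le\ \mathcal Z^\dagger U^\dagger HU\mathcal Z-E'\ \le\ (1+\eta M^4)K_M+\eta ,\tag{8.1}$$
where $\eta M^4=o(1)$.

The operator $K_M$ is a direct sum of three kinds of terms:

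- On the range of $P_M^\perp$ it is at least $cM$.
- In a well $\alpha>q_0$ it is at least $c|\Lambda|$.
- In a well $\alpha\le q_0$ it is unitarily equivalent to $\Pi\,d\Gamma(\mathsf t^{\Lambda,\alpha})\Pi$ on $\{N\le M\}$.

### Theorem 1 under (W)

Here $q_0=q$. Take $M$ to be a large constant. The zero-particle sector has energy $0$. By Lemma 3, the one-particle sector has eigenvalues $\lambda_l+O(1/n)$, and all higher sectors lie above $2\gamma-O(1/n)$. The min–max principle and (8.1) give (a) and (b).

The splitting bound in (c) is the bound on $W_0$. Put $\Psi_\alpha=U\mathcal Z\Omega_\alpha$. Choose $X\supset z$ and let $B=B_R(X)$. As in (5.3), $U^\dagger N_z^\alpha U$ is within $1$ of $U_B^\dagger N_z^\alpha U_B$. Conjugation by $\mathcal Z$ changes the latter by at most $\eta n$. By (4.5) applied to the vacuum, its expectation in $\Omega_\alpha$ is at most $C|B|+\eta n$. This proves (c).

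### Reduction of (W′) to (W)

Let $h_X^{\ge2}$ be the part of $h_X^0$ of degree at least two in the expansion of Lemma 1. The degree-one parts cancel in the sum over $X$, because $\omega$ is a minimum. So $\sum_X h_X^0=\sum_X h_X^{\ge2}+\text{const}$.

For a union of cells $Y$, let $H_Y$ collect the monomials of $\sum_X h_X^{\ge2}$ supported in $Y$. Applying (W′) to states equal to $\omega$ outside $Y$ shows that the classical energy of $H_Y$ is at least $N_Y(\varphi)/k$.

Apply Lemma 6 to the graph of cells, in which two cells are adjacent if they share a block. Take $\ell$ to be a large constant. Then
$$\sum_Xh_X^{\ge2}=\sum_z\mathbb E\,H_{Y_z}+\sum_Xr_X ,$$
where $r_X$ is the average of the monomials of $h_X^{\ge2}$ cut by the partition. By the coefficient bounds in Lemma 1, the classical energy of $r_X$ is at most $\delta N_X(\varphi)$ in absolute value, with $\delta=C\ell^{-1}\log\ell$.

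Take the balls $B_{2\ell}(z)$ as new blocks. Assign $\mathbb E(H_{Y_z}-N_{Y_z}/k)$ to the ball about $z$. Assign $r_X+\delta N_X$ to a ball containing $X$. These terms have nonnegative classical energy, vanishing at $\omega$.

What remains is $\sum_zc_zN_z$, with $c_z\ge1/(2k)$ when $\ell$ is large. Share each $c_zN_z$ equally among the balls containing $z$. Finally, assign each $h^1_X$ to a ball containing $X$. The new decomposition satisfies (W) with a larger $k$, and the frequencies are unchanged. This completes the proof of Theorem 1. ∎

### Theorem 2

For each $z\subset X$, add to $h_X^0$ the penalty
$$C_3|z|^{-1}\sum_{i<j\in z}(1-\mathrm{Swap}_{ij}).$$
This changes neither $H$ on the symmetric subspace nor the frequencies on $\mathfrak h_{\rm sym}$.

Let $\rho_i=|\varphi_i\rangle\langle\varphi_i|$, and let $\bar\rho_z$ be their average over the cell. The classical energy of the penalty is $C_3\mathcal V_z/2$, where
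$$\mathcal V_z=\sum_{i\in z}\|\rho_i-\bar\rho_z\|_{\rm HS}^2=|z|\,(1-\operatorname{Tr}\bar\rho_z^2).$$
Let $\hat\rho_z$ project onto a top eigenvector of $\bar\rho_z$. Then $\|\hat\rho_z-\bar\rho_z\|_1\le2\mathcal V_z/|z|$.

The original $\mathcal E_X$ is multi-affine in the $\rho_i$, with first derivatives $O(1)$ and second derivatives $O(1/n)$. In its Taylor expansion about $\bar\rho$, the term linear in $\rho-\bar\rho$ vanishes by permutation invariance. Hence
$$|\mathcal E_X(\rho)-\mathcal E_X(\hat\rho)|+|N_X^\alpha(\rho)-N_X^\alpha(\hat\rho)|\le C\sum_{z\subset X}\mathcal V_z .$$
For large $C_3$, the penalized system therefore satisfies (W), or (W′), for all product states.

Every construction above commutes with permutations within cells. We may thus restrict (8.1) to the symmetric subspace, and Lemma 3 to $\mathfrak h_{\rm sym}$. This gives (a)–(c).

The symmetric spin vectors with $N\le M$ are exactly the vectors $\Pi\psi$, with $\psi$ in the Fock space over $\mathfrak h_{\rm sym}$ and $N\le M$. For such $\psi$,
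$$\|(1-\Pi)\psi\|^2\le\sum_z|z|^{-1}\langle\psi,N_z(N_z-1)\psi\rangle\le M^2n^{-1}\|\psi\|^2 .$$
By min–max, the eigenvalues of $\Pi\,d\Gamma(\mathsf t^\Lambda)\Pi$ on this space are within $CM^2n^{-1/2}$ of the free-magnon energies with at most $M$ particles. Choosing $M=C(1+\mu_j)$ in (8.1) proves (2.1). ∎

### Theorem 3

By (4.2) and Lemma 3,
$$\sum_Xe_X^{\Lambda,\alpha}=E_{\rm sw}^\alpha+O(|\Lambda|/n).$$
By homogeneity, the summands do not depend on $X$. With (5.3), this gives
$$e_X^{B_R(X),\alpha}-e_X^{B_R(X),1}\ge\frac1{2k}\qquad(\alpha>q_0).$$
So (7.1) holds, and hence so does (8.1). The wells $\alpha>q_0$ contribute only energies above $c|\Lambda|$, and the preceding arguments apply unchanged.

In the large-spin setting, the penalized system has additional modes orthogonal to $\mathfrak h_{\rm sym}$. By permutation invariance, $\sum_X\mathsf B_X$ has norm $O(1/n)$ on them. By (3.3), their contribution to $E^\alpha_{\rm sw}$ is $O(|\Lambda|/n)$. The hypothesis on the zero-point energies therefore carries over, which completes the proof. ∎
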